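# The Bouchaud–Georges superdiffusion law beyond perturbation theory: a universal lower bound and a breakdown in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Brownian particle in a steady incompressible Gaussian flow on $\mathbb R^d$ whose correlations decay like $|x|^{-2(1-\gamma)}$, with $0<\gamma<1$. Its mean square displacement is predicted to grow like $t^{2/(2-\gamma)}$. This has been proved only for small $\gamma$. For every $d\ge2$ and every $\gamma$, we prove annealed lower bounds with exactly the predicted exponent, and we prove power-law superdiffusion in almost every flow. We also show that the prediction is false in the plane for all $\gamma>\gamma_1$, for some $\gamma_1<2/3$. In that range the second moment in almost every flow is polynomially smaller than predicted, while its average over flows has a strictly larger growth exponent than predicted.

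## 1. Introduction

A basic problem of turbulent transport is to deduce the long-time behaviour of a passive tracer from the statistics of the velocity field. Central limit theorems are known when the field decorrelates quickly. Pang and Sandrić [PaS] review this literature and treat space-independent fields driven by jump diffusions. We study the opposite regime, in which long-range spatial correlations produce anomalous transport.

Fix $d\ge2$, $\gamma\in(0,1)$, $\nu>0$ and $\Lambda\ge1$. Let $b$ be a centred stationary Gaussian vector field on $\mathbb R^d$ with
$$\mathbb E[b(x)\otimes b(0)]=\int e^{i\xi\cdot x}\,\Pi(\xi)S(\xi)\,d\xi,\qquad \Pi(\xi)=I-\frac{\xi\otimes\xi}{|\xi|^2},$$
where $S$ is even and
$$\Lambda^{-1}|\xi|^{2-2\gamma-d}\mathbf 1_{|\xi|\le1}\le S(\xi)\le\Lambda|\xi|^{2-2\gamma-d},\qquad \int|\xi|^nS\,d\xi<\infty\quad(n\ge0).\tag{1.1}$$
Almost surely $b$ is smooth and divergence-free, and $|b(x)|=O(\sqrt{\log|x|})$. The tracer solves
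$$dX_t=b(X_t)\,dt+\sqrt{2\nu}\,dW_t,\qquad X_0=0.$$

We write $P^b,E^b$ for the *quenched* law, in which $b$ is fixed. We write $\mathbb P,\mathbb E,\|\cdot\|_p$ for the *annealed* law, which also averages over $b$. Put
$$H=\frac1{2-\gamma},\qquad X_t^*=\sup_{s\le t}|X_s|,\qquad \mathcal M(t)=t\int_1^t\mathbb E|X_s|^2\,\frac{ds}{s^2}.$$
The quantity $\mathcal M$ is a time-smoothed mean square displacement. If $\mathbb E|X_t|^2\asymp t^{a}$ with $a>1$, then $\mathcal M(t)\asymp t^a$ for large $t$.

### The prediction and previous results

Renormalization group arguments ([BCGL], [HK], [BG, §4.3.2.2]) predict that in every dimension $d\ge2$, for typical $b$,
$$E^b|X_t|^2\asymp t^{2H}.\tag{1.2}$$
The exponent is predicted to be exact. See [ABK2, §1.1] for the history.

- Komorowski and Olla [KO] proved annealed superdiffusivity in the sense of Laplace transforms. For steady flows their bounds do not reach the predicted exponent.
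- In the borderline case $\gamma=0$, the law $t\sqrt{\log t}$ was established in [CHT], [CMOW] and [ABK1].
- The best result for $\gamma>0$ is due to Armstrong, Bou-Rabee and Kuusi [ABK2]. They prove (1.2), with matching annealed bounds, **for sufficiently small $\gamma$**. Their class of self-similar fields includes the Gaussian field without ultraviolet cutoff. They note that the physics prediction for larger $\gamma$ is an extrapolation.

### New results

None of our results needs a small parameter. The first gives the predicted exponent as an annealed lower bound.

**Theorem 1.** Let $d\ge2$ and $\gamma\in(0,1)$.

(a) There is $c>0$ such that $\mathcal M(t)\ge ct^{2H}$ for all large $t$. In particular, $\limsup_{t\to\infty}t^{-2H}\mathbb E|X_t|^2>0$.

(b) For every $p>2-\gamma$ there is $c>0$ such that $\|X_t^*\|_p\ge ct^H$ for all $t\ge1$.

(c) If $\mathbb E|X_t|^2\le Ct^{2H}$ for all $t\ge1$, then $\mathbb E|X_t|^2\ge ct^{2H}$ for all $t\ge1$.

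The second disproves (1.2), and also its annealed version.

**Theorem 2.** Let $d=2$.

(a) There is $\kappa=\kappa(\gamma,\Lambda)>0$ such that for every $p\ge2$, almost surely,
$$E^b[(X_t^*)^p]\le t^{\frac p{2\gamma}-\kappa}\quad\text{for all large }t.$$

(b) There is $\gamma_1=\gamma_1(\Lambda)<2/3$ such that for every $\gamma\in(\gamma_1,1)$ there is $\delta>0$ with the following properties. Almost surely,
$$E^b[(X_t^*)^2]\le t^{2H-\delta}\quad\text{for all large }t.$$
On the other hand, for all large $t$,
$$\mathbb E[(X_t^*)^2]\ge t^{2H+\delta}\qquad\text{and}\qquad\mathcal M(t)\ge t^{2H+\delta}.$$

As $\gamma\uparrow1$, (1.2) predicts nearly ballistic motion. By (a), the motion in almost every planar flow is instead nearly diffusive.

The quenched bounds in Theorem 2 also hold without ultraviolet cutoff, that is, for a fractional Brownian stream function (Remark 4.4). Together with [ABK2], this shows that the planar model has a transition: (1.2) is true for small $\gamma$ and false for $\gamma\ge2/3$.

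By Theorem 2, annealed lower bounds can be carried by atypical flows. The third result shows that typical flows are nevertheless always superdiffusive.

**Theorem 3.** For every $d\ge2$ and $\gamma\in(0,1)$ there is $\delta=\delta(d,\gamma,\Lambda)>0$ such that, almost surely,
$$\sup_{y\in\mathbb R^d}P^b\big(|X_t-y|\le t^{1/2+\delta}\big)\le t^{-\delta}\quad\text{for all large }t.$$
In particular, the quenched variance of $X_t$ is at least $\frac12t^{1+2\delta}$ for all large $t$.

The proof of Theorem 1(a) does not use Gaussianity, and it applies to the *randomly oriented Manhattan lattice*. In this model each horizontal and vertical line of $\mathbb Z^2$ gets an independent fair orientation. The walker jumps at rate one along each of the two oriented lines through its position. Ledger, Tóth and Valkó [LTV] proved a lower bound $t^{5/4}$ and an upper bound $t^{3/2}$ for the mean square displacement, in the sense of Laplace transforms. The conjectured order is $t^{4/3}$; see [LTV] and [Ng].

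**Corollary 4.** For the walk on the planar randomly oriented Manhattan lattice, $\mathcal M(t)\ge ct^{4/3}$ for all large $t$. In particular, $\limsup_{t\to\infty} t^{-4/3}\mathbb E|X_t|^2>0$.

We do not prove the upper bound in (1.2) in any new case, and it may hold for all $\gamma$ when $d\ge3$. We also do not identify the planar threshold or the true exponents above it.

Throughout, $c,C$ denote positive constants that may depend on the model and on fixed exponents, but not on times or length scales.

## 2. Preliminaries

By a *stationary field* we mean a translation-covariant measurable function of $b$. The first lemma is classical; see [PoS].

**Lemma 2.1.** Let $X$ and $\widehat X$ be the diffusions started at $0$ with drifts $b+v$ and $-b-v$, where $v\in\mathbb R^d$. Under the annealed law:

(i) $\big(b(X_t+\cdot),(X_{t-s}-X_t)_{s\le t}\big)$ has the law of $\big(b,(\widehat X_s)_{s\le t}\big)$.

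(ii) $\big(b(X_t+\cdot),X_{t+\cdot}-X_t\big)$ has the law of $(b,X)$. The same holds for $\widehat X$.

*Proof.* By incompressibility, the two transition densities satisfy $p_s(x,y)=\widehat p_s(y,x)$. Write a finite-dimensional distribution as the integral of a product of densities along points $0=x_0,x_1,\dots,x_n$. Replace $b$ by $b(\cdot-x_n)$, which has the same law, and substitute $y_i=x_{n-i}-x_n$. This gives (i). Hence $b(X_t+\cdot)$ has the law of $b$, and the Markov property gives (ii). ∎

In particular, $\mathbb EX_t=vt$. For fixed $t$, every moment of $X_t^*$ is bounded uniformly in $|v|\le1$.

Return to $v=0$ and set $D(t)=\mathbb E|X_t|^2/t$. Let $t=2^ns$ with $s\in[1,2]$. Dyadic chaining and stationarity of increments give
$$\|X_t^*\|_2\le2^{n/2}\|X_s^*\|_2+\sum_{j=0}^n2^{(n-j)/2}\|X_{2^js}\|_2\le C\sqrt t\Big(1+\sum_{j=0}^nD(2^js)^{1/2}\Big).\tag{2.1}$$

Write $b(x)=\int e^{i\xi\cdot x}\,\widehat b(d\xi)$, and define the stream matrix
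$$k_{mj}(x)=\int(e^{i\xi\cdot x}-1)\,\frac{\xi_m\widehat b_j(d\xi)-\xi_j\widehat b_m(d\xi)}{i|\xi|^2}.$$
It is antisymmetric, has stationary increments, and satisfies $b_j=\sum_m\partial_mk_{mj}$. Put $\alpha=\gamma/2$. For a cube $Q$ of side $\ell$, define the normalized Hölder seminorm
$$U(Q)=\ell^{\alpha-\gamma}[k]_{C^\alpha(Q)}.$$

**Lemma 2.2.** If the sides of $Q_1,\dots,Q_N$ are distinct powers of $2$, then
$$\mathbb E\exp\sum_{n=1}^N U(Q_n)\le e^{CN}.$$
Here $C=C(d,\gamma,\Lambda)$ is locally bounded in $\gamma\in(0,1)$.

*Proof.* Decompose $k=\sum_{j\in\mathbb Z}k^{(j)}$ into independent fields with frequencies $2^{-j}\le|\xi|<2^{1-j}$. Let $U_j(Q)$ be the seminorm $U(Q)$ of $k^{(j)}$. By (1.1), for every $\beta\in[0,1]$,
$$\mathbb E|k^{(j)}(x)-k^{(j)}(y)|^2\le C2^{2j(\gamma-\beta)}|x-y|^{2\beta}.$$

Suppose $Q$ has side $2^m$. Rescale it to the unit cube and apply Kolmogorov's criterion, with $\beta=1$ if $j\ge m$ and $\beta=3\gamma/4$ otherwise. This gives
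$$\mathbb EU_j(Q)\le C2^{-a|j-m|},\qquad a=\min(\gamma/4,1-\gamma).$$
Thus the independent variables $Y_j=\sum_nU_j(Q_n)$ have means $\mu_j\le C$, and $\sum_j\mu_j\le CN$.

Each $Y_j$ is a seminorm of a Gaussian field. Gaussian concentration therefore gives $\mathbb Ee^{Y_j}\le e^{\mu_j+C\mu_j^2}\le e^{C\mu_j}$. Take the product over $j$. ∎

## 3. The annealed lower bound

### Proof of Theorem 1(a)

The large-scale circulation of $b$ must be carried by the trajectories. We quantify this by the dyadic telescoping used in Young integration.

Let $\rho$ be a smooth, even, compactly supported probability density. For $R\ge1$ put
$$\rho_R=R^{-d}\rho(\cdot/R),\qquad b_R=\rho_R*b,\qquad g=\rho_R*\frac{b_R}{|b_R|},$$
with $0/0=0$. The field $g$ is stationary, $|g|\le1$, and $|\nabla g|\le C/R$. By stationarity and (1.1),
$$\mathbb E[g(0)\cdot b(0)]=\mathbb E|b_R(0)|\ge cR^{\gamma-1}.\tag{3.1}$$

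Define
$$f(s)=\frac1s\mathbb E[g(0)\cdot X_s]=\frac1s\int_0^s\mathbb E[g(0)\cdot b(X_r)]\,dr.$$
For $s\in[1,2]$, replacing $g(0)$ by $g(X_r)$ in the last expression costs at most $C/R$. Lemma 2.1(ii) and (3.1) then give
$$f(s)\ge cR^{\gamma-1}-C/R\qquad(1\le s\le2).$$

For every $s>0$, Lemma 2.1(ii) also gives $\mathbb E[g(X_s)\cdot(X_{2s}-X_s)]=sf(s)$. Therefore
$$f(s)-f(2s)=\frac1{2s}\mathbb E\big[(g(X_s)-g(0))\cdot(X_{2s}-X_s)\big]\le\frac CRD(s).$$
Finally, $f(t)\le\sqrt{D(t)/t}$.

Let $t=2^ns$ with $s\in[1,2]$. Choose $R=t^H$, so that $R^2/t=R^\gamma=t^{2H-1}$. Telescoping and multiplying by $R$, we obtain
$$cR^\gamma\le C+C\sum_{j<n}D(2^js)+\sqrt{R^\gamma D(t)}.$$
By Young's inequality,
$$\sum_{j=0}^nD(2^js)\ge c\,2^{n(2H-1)}-C.$$
Integrate against $ds/s$ over $[1,2]$. The left side becomes $\int_1^{2^{n+1}}D(s)\,ds/s$, which proves (a). ∎

### Proof of Corollary 4

Let $b(x)=(\omega_1(x_2),\omega_2(x_1))$ record the orientations of the two lines through $x$. Given $b$, the process $X_t-\int_0^tb(X_s)\,ds$ is a martingale. The jump rates are bounded and doubly stochastic, so Lemma 2.1(ii) holds for the walk and its moments are bounded on bounded time intervals.

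Restrict $\rho_R$ to $\mathbb Z^2$ and normalize it. For large $R$, the field $g$ is again $C/R$-Lipschitz. Khintchine's inequality gives $\mathbb E|b_R(0)|\ge cR^{-1/2}$. The preceding proof used nothing else, so it applies with $\gamma=1/2$. ∎

### Proof of Theorem 1(b) and (c)

Adding a constant drift $v$ changes the mean displacement by exactly $vt$. Inside a ball of radius $R$, a drift smaller than $R^{\gamma-1}$ is hard to distinguish from a fluctuation of $b$. Comparing these facts gives an inequality of Cramér–Rao type. Perturbing a family of stationary states in this way is in the spirit of [BS].

Fix $t\ge1$. For $v\in\mathbb R$, let $\mathbb P_v,\mathbb E_v$ denote the annealed law for the drift $b+ve_1$.

**Lemma 3.1.** Let $R\ge\sqrt t$. Let $F$ be a bounded functional of $(X_s)_{s\le t}$ that vanishes unless $X_t^*<R$. Then
$$\frac d{dv}\mathbb E_vF=\mathbb E_v[F\zeta_R],$$
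where $(\mathbb E_v|\zeta_R|^q)^{1/q}\le C_qR^{1-\gamma}$ for every $q<\infty$.

*Proof.* Choose a divergence-free field $h\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ equal to $e_1$ on $B_2$. Choose a Schwartz function $\varrho$ with integral one and Fourier support in the unit ball. Put $h_R=\varrho*h(\cdot/R)$.

Then $|h_R-e_1|\le C/R$ on $B_R$. Moreover $h_R$ lies in the Cameron–Martin space $\mathcal H$ of $b$, and (1.1) gives
$$\|h_R\|_{\mathcal H}^2\le C\int R^{2d}|\widehat h(R\xi)|^2|\xi|^{d-2+2\gamma}\,d\xi\le CR^{2-2\gamma}.$$
Let $I_R$ be the associated centred Gaussian linear functional of $b$. Its variance is $\|h_R\|^2_{\mathcal H}$. Put
$$N_t=(2\nu)^{-1/2}\int_0^t\mathbf 1_{|X_s|<R}\,(e_1-h_R)(X_s)\cdot dW_s.$$
Its bracket satisfies $\langle N\rangle_t\le Ct/R^2\le C$.

Write
$$b+(v+w)e_1=(b+wh_R)+ve_1+w(e_1-h_R).$$
The expectation of $F$ depends only on the drift in $B_R$, so we may restrict the last term to $B_R$. Remove $wh_R$ by the Cameron–Martin formula, and remove the last term by Girsanov's formula. With $\zeta_R=I_R+N_t$, this gives
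$$\mathbb E_{v+w}F=\mathbb E_v\Big[F\exp\Big(w\zeta_R-\frac{w^2}2\big(\|h_R\|_{\mathcal H}^2+\langle N\rangle_t\big)\Big)\Big].$$
Since $\zeta_R$ has all exponential moments, we may differentiate at $w=0$. ∎

Let $p>2-\gamma$ and $R_j=2^j(\|X_t^*\|_p+\sqrt t)$, where the norm is taken at $v=0$. Put
$$A_0=\{X_t^*<R_0\},\qquad A_j=\{R_{j-1}\le X_t^*<R_j\}\quad(j\ge1),\qquad F_j=(e_1\cdot X_t)\mathbf 1_{A_j}.$$
Then $vt=\sum_j\mathbb E_vF_j$.

By Lemma 3.1, the derivative of the $j$th term is bounded by $CR_j^{2-\gamma}\mathbb P_v(A_j)^{1/2}$. This is summable uniformly in $|v|\le1$, because $X_t^*$ has all moments. We may therefore differentiate term by term:
$$t=\sum_j\mathbb E[F_j\zeta_{R_j}].$$

Choose $q$ so large that $p-1-p/q>1-\gamma$. Since $\mathbb P(A_j)\le2^{-(j-1)p}$, Hölder's inequality yields
$$t\le C\|X_t\|_p\sum_jR_j^{1-\gamma}\,\mathbb P(A_j)^{1-\frac1p-\frac1q}\le C\|X_t\|_p\big(\|X_t^*\|_p+\sqrt t\big)^{1-\gamma}.\tag{3.2}$$
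It follows that $\|X_t^*\|_p\ge c\min(t^H,t^{(1+\gamma)/2})=ct^H$, which is (b).

Under the hypothesis of (c), inequality (2.1) gives $\|X_t^*\|_2\le Ct^H$. Then (3.2) gives $\|X_t\|_2\ge ct^{1-H(1-\gamma)}=ct^H$. ∎

## 4. Breakdown in the plane

A planar flow conserves its stream function, so only molecular diffusion carries the particle across streamlines. The importance of closed streamlines is classical in physics; see [RY] and [I]. Recently, [BBDM] ruled out anomalous dissipation for a class of continuous random planar fields on the torus. Their result does not cover our setting, where the scaling limit of $b$ has negative regularity $\gamma-1$.

We show that reaching distance $R$ requires a change of nearly $R^\gamma$ in the stream function. We then show that the stream function changes more slowly than $\sqrt t$ along the trajectory.

Let $d=2$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Split the frequencies of $b$ at $|\xi|=1$:
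$$b=\nabla^\perp\psi+\nabla^\perp\phi.$$
The high-frequency stream function $\phi$ is a stationary Gaussian field, with variance bounded in terms of $\gamma$ and $\Lambda$. The low-frequency stream function $\psi$ is normalized by $\psi(0)=0$. It has stationary increments, with spectral density
$$\sigma(\xi)=|\xi|^{-2}S(\xi)\mathbf 1_{|\xi|\le1}\asymp|\xi|^{-2-2\gamma}\mathbf 1_{|\xi|\le1}.$$
The field $\nabla^\perp\psi$ itself satisfies (1.1), and its stream matrix has $k_{12}=\psi$. So Lemma 2.2 applies to $\psi$.

The constants in Lemmas 4.1 and 4.2 and in Proposition 4.3 depend on $S$ only through $\gamma$ and $\Lambda$.

### Barriers

Define
$$\Gamma(R)=\max_{0\le r\le R}\ \min_{|x|=r}\psi(x).$$
Every continuous path from $0$ to distance $R$ visits a point where $\psi\ge\Gamma(R)$.

**Lemma 4.1.** There is $\kappa_0=\kappa_0(\gamma,\Lambda)\in(0,1]$, locally bounded away from zero in $\gamma$, such that
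$$\mathbb P\big(\Gamma(R)<r^\gamma\big)\le C(r/R)^{\kappa_0}\qquad(1\le r\le R).$$

*Proof.* Choose a smooth radial function $\mu\ge0$ supported in $\{1/2<|\xi|<1\}$. Normalize it so that
$$h(x)=\int(1-\cos(\xi\cdot x))\,\mu(\xi)\,d\xi$$
equals $1$ on the unit circle. Then $0\le h(x)\le C\min(1,|x|^2)$.

Let $J$ be a large power of $2$, chosen below. Let $r_1<\dots<r_N$ be the powers of $J$ in $[r,R]$, and put $h_n=r_n^\gamma h(\cdot/r_n)$. The squared Cameron–Martin norm of $h_n$ for the field $\psi$ is
$$\int r_n^{2\gamma+4}\mu(r_n\xi)^2\sigma(\xi)^{-1}\,d\xi\asymp1.$$
The $h_n$ are orthogonal, because the functions $\mu(r_n\cdot)$ have disjoint supports. Consequently
$$\psi=\sum_{n=1}^Ng_nh_n+\psi',$$
where $g_1,\dots,g_N,\psi'$ are independent and the $g_n$ are centred Gaussians with variances in $[c,C]$.

Put $u_n=r_n^{-\gamma}\sup_{B_{r_n}}|\psi'|$. Since $\psi'=\mathbb E[\psi\mid\psi']$, Jensen's inequality and Lemma 2.2 for the squares $[-r_n,r_n]^2$ give
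$$\mathbb E\exp\Big(\frac12\sum_nu_n\Big)\le e^{CN}.$$
So there is $M$, independent of $J$, such that with probability at least $1-e^{-N}$ at least $N/2$ indices satisfy $u_n\le M$.

Given $\psi'$, the events $\{g_n\ge M+2\}$ are independent, and each has probability at least some $p_0>0$. By Chernoff's bound, outside an event of probability $2e^{-cN}$, at least $p_0N/4$ indices satisfy
$$u_n\le M\quad\text{and}\quad g_n\ge M+2.\tag{4.1}$$

It remains to control the cross terms
$$\epsilon_n=r_n^{-\gamma}\sup_{|x|=r_n}\sum_{m\ne n}|g_m|h_m(x)\le C\sum_{m\ne n}J^{-\gamma|m-n|}|g_m|.$$
With probability at least $1-e^{-N}$ we have $\sum_m|g_m|\le CN$, and then $\sum_n\epsilon_n\le C'J^{-\gamma}N$. Fix $J$ so that $C'J^{-\gamma}<p_0/4$.

Off the exceptional events, some index now satisfies both (4.1) and $\epsilon_n\le1$. For that index, $\psi\ge r_n^\gamma\ge r^\gamma$ on the circle $|x|=r_n$. The exceptional events have total probability at most $3e^{-cN}$, and $N\ge\log_J(R/r)-1$. All choices are locally uniform in $\gamma$. ∎

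### The stream function along the trajectory

The next estimate is the forward–backward martingale argument of Lyons and Zheng [LZ].

**Lemma 4.2.** If $V$ is a smooth stationary vector field and $q\ge2$, then
$$\Big\|\int_0^t\nabla\cdot V(X_s)\,ds\Big\|_q\le C(q,\nu)\sqrt t\,\|V(0)\|_q.$$

*Proof.* With $s_i=it/n$, define the following limits in probability as $n\to\infty$:
$$M=\lim\sum_iV(X_{s_i})\cdot(X_{s_{i+1}}-X_{s_i})-\int_0^t(V\cdot b)(X_s)\,ds,$$
$$M'=\lim\sum_iV(X_{s_{i+1}})\cdot(X_{s_i}-X_{s_{i+1}})+\int_0^t(V\cdot b)(X_s)\,ds.$$
Then $M=\sqrt{2\nu}\int_0^tV(X_s)\cdot dW_s$. By Lemma 2.1(i), $M'$ has the law of the corresponding stochastic integral for $\widehat X$.

The Burkholder–Davis–Gundy inequality and Lemma 2.1(ii) bound both $L^q$ norms by $C\sqrt t\,\|V(0)\|_q$. The sum $M+M'$ is minus the covariation of $V(X)$ and $X$, so it equals $-2\nu\int_0^t\nabla\cdot V(X_s)\,ds$. ∎

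Applying this directly to $\psi(X_t)$ gives fluctuations of order at most $\sqrt t$, and hence the threshold $2/3$. To go below $2/3$, we first erase the small vortices from $\psi$.

**Proposition 4.3.** Let $p\ge2$ and
$$a_p=\frac1{2\gamma}-\frac{\kappa_0}{600p}.$$
There is a random variable $R_*$, depending only on $\psi$, such that for $R,t\ge1$,
$$\mathbb P(R_*>R)\le CR^{-c},\qquad\big\|(X_t^*-R_*)_+\big\|_p\le Ct^{a_p}.$$

*Proof.* Fix $t\ge1$. Put $r=t^{1/64}$ and $q=2p/\gamma>2$.

*Step 1: erasing small vortices.* Let $\Phi_s$ be the area-preserving flow of $\nabla^\perp\psi$. Let $A$ be the set of points whose orbit has diameter at most $r$. If $\Gamma(r/2)>0$, the orbit of $0$ stays in $B_{r/2}$. Lemma 4.1 therefore gives
$$\mathbb P(0\notin A)\le Cr^{-\kappa_0}.\tag{4.2}$$

For $x\in A$, let $m(x)$ be the upper right corner of the bounding box of its orbit. For $y\in\mathbb R^2$, the set
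$$A_y=\{x\in A:m(x)\in y+[0,1)^2\}$$
is flow-invariant and contained in $B(y,4r)$. For every test function $\varphi$,
$$\int_{A_y}\nabla^\perp\psi\cdot\nabla\varphi=\frac d{ds}\Big|_{s=0}\int_{A_y}\varphi\circ\Phi_s=0.$$
Thus $\mathbf 1_{A_y}\nabla^\perp\psi$ is divergence-free. It equals $\nabla^\perp\chi_y$ for a unique Lipschitz function $\chi_y$ vanishing outside $B(y,4r)$.

The field $\chi=\int\chi_y\,dy$ is stationary and locally Lipschitz, and
$$\nabla\chi=\mathbf 1_A\nabla\psi,\qquad|\chi(x)|\le Cr^3\sup_{B(x,8r)}|\nabla\psi|\le C\,\Xi\,r^4(1+|x|)^{\gamma/2}.\tag{4.3}$$
Here $\Xi=\sup_x(1+|x|)^{-\gamma/2}|\nabla\psi(x)|$, which has all moments.

Put $f=\psi-\chi$. Its gradient $\mathbf 1_{A^c}\nabla\psi$ is stationary. By (4.2) and the Cauchy–Schwarz inequality,
$$\nabla^\perp\psi\cdot\nabla f=0,\qquad\|\nabla f(0)\|_{2q}\le Cr^{-\kappa_0/(4q)}.\tag{4.4}$$

*Step 2: $f$ changes slowly along the trajectory.* Let $f_\varepsilon$ be a standard mollification of $f$. Then
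$$(\nu\Delta+b\cdot\nabla)f_\varepsilon=\nabla\cdot V_\varepsilon+\nabla^\perp\psi\cdot\nabla f_\varepsilon,\qquad V_\varepsilon=\nu\nabla f_\varepsilon-\phi\,\nabla^\perp f_\varepsilon.$$
The field $V_\varepsilon$ is smooth and stationary, and $\|V_\varepsilon(0)\|_q\le C\|\nabla f(0)\|_{2q}$.

Translations act strongly continuously on $L^{2q}(\mathbb P)$, so $\nabla f_\varepsilon(0)\to\nabla f(0)$ in that space. By (4.4), $\|(\nabla^\perp\psi\cdot\nabla f_\varepsilon)(0)\|_q\to0$.

Apply Itô's formula to $f_\varepsilon(X_s)$. Bound the martingale by the Burkholder–Davis–Gundy inequality and the divergence term by Lemma 4.2. The remaining term tends to zero by Lemma 2.1(ii). Letting $\varepsilon\to0$, we get
$$\|f(X_s)-f(0)\|_q\le C\sqrt s\,r^{-\kappa_0/(4q)}\qquad(s\ge0).$$
The process $f(X_s)$ has stationary increments and $q>2$. Kolmogorov's criterion shows that $F_t=\sup_{s\le t}|f(X_s)-f(0)|$ satisfies
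$$\|F_t\|_q\le Ct^{\frac12-\frac{\kappa_0}{256q}}.\tag{4.5}$$

*Step 3: confinement.* Choose $\theta\in(3\gamma/4,\gamma)$ so close to $\gamma$ that
$$\frac1\theta\Big(\frac12-\frac{\kappa_0}{256q}\Big)\le a_p.$$
This is possible because the left side equals $\frac1{2\gamma}-\frac{\kappa_0}{512p}$ at $\theta=\gamma$.

Lemma 4.1 gives $\mathbb P(\Gamma(R)<R^\theta)\le CR^{-\kappa_0(1-\theta/\gamma)}$. Sum this over dyadic $R$ and use the monotonicity of $\Gamma$. We obtain $R_*\ge1$, not depending on $t$ and with the stated tail, such that
$$\Gamma(R)\ge(R/2)^\theta\qquad\text{for all }R\ge R_*.$$

On the event $X_t^*\ge R_*$, (4.3) gives
$$(X_t^*/2)^\theta\le\Gamma(X_t^*)\le\sup_{s\le t}\psi(X_s)\le F_t+C\,\Xi\,r^4(X_t^*)^{\gamma/2}.$$
Since $\theta-\gamma/2\ge\gamma/4$, it follows that
$$(X_t^*-R_*)_+\le CF_t^{1/\theta}+C\,\Xi^{4/\gamma}\,t^{1/(4\gamma)}.$$
Take $L^p$ norms, and use (4.5), $p/\theta\le q$ and $1/(4\gamma)\le a_p$. ∎

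### Proof of Theorem 2

By Proposition 4.3, Markov's inequality and Borel–Cantelli, almost surely
$$E^b\big[(X^*_{2^n}-R_*)_+^p\big]\le n^22^{npa_p}\quad\text{for all large }n.$$
Since $R_*$ is finite and $X_t^*$ is monotone in $t$, part (a) follows with $\kappa=\kappa_0/700$.

The function $1/\gamma-2/(2-\gamma)$ vanishes at $\gamma=2/3$ and is negative for $\gamma>2/3$. Also, $\kappa$ is bounded away from zero for $\gamma$ near $2/3$. Hence there is $\gamma_1<2/3$ such that
$$2a_2<\frac1\gamma-\kappa<2H\qquad\text{for all }\gamma\in(\gamma_1,1).$$
Part (a) with $p=2$ now gives the quenched assertion in (b).

For the annealed assertions, fix $a\in(a_2,H)$ and $p'\in(2-\gamma,2)$. Proposition 4.3 gives $\mathbb P(X_t^*>t^a)\le Ct^{-\varepsilon}$ for some $\varepsilon>0$. By Theorem 1(b) and Hölder's inequality,
$$ct^{p'H}\le\mathbb E[(X_t^*)^{p'}]\le t^{p'a}+\big(\mathbb E[(X_t^*)^2]\big)^{p'/2}(Ct^{-\varepsilon})^{1-p'/2}.$$
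The term $t^{p'a}$ is negligible. So for large $t$,
$$\mathbb E[(X_t^*)^2]\ge ct^{2H+\varepsilon(2-p')/p'}.$$

Finally, square (2.1) and integrate against $ds/s$ over $[1,2]$. This gives
$$\mathbb E[(X^*_{2^n})^2]\le C(n+2)\big(2^n+\mathcal M(2^{n+1})\big).$$
Since $\mathcal M$ is increasing, its lower bound follows for any $\delta<\varepsilon(2-p')/p'$. ∎

**Remark 4.4 (no ultraviolet cutoff).** Suppose $S(\xi)$ is a constant multiple of $|\xi|^{-2\gamma}$ on all of $\mathbb R^2$. The stream function is then a fractional Brownian field. As in [ABK2], let $X$ be the diffusion generated by $\nabla\cdot(\nu I+k)\nabla$.

Truncate the frequencies at $|\xi|\le n$. The truncated fields satisfy (1.1) with the same $\Lambda$, and they share the same $\psi$ and $R_*$. Their stream matrices converge to $k$ locally uniformly, almost surely.

The probability $P^b(X_t^*<R)$ is the value at $(t,0)$ of the solution of the Cauchy–Dirichlet problem in $B_R$ with initial datum $1$. It converges as $n\to\infty$, by the energy estimate and the interior De Giorgi–Nash estimate. By Fatou's lemma, Proposition 4.3 holds for the limit. Hence so do the quenched bounds of Theorem 2.

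## 5. Superdiffusion in almost every flow

Suppose the gradient of a solution is nearly a nonzero constant on a large cube. Then the transport term is too large for diffusion to balance. So the gradient must fluctuate at most scales, and its coarse averages carry only a small part of the energy. This improves Nash's heat kernel bound.

The iteration below is a weighted martingale form of hole-filling. Estimates of averaged gradients of solutions by their energy are also central to [ABK1] and [ABK2].

We write $\langle\cdot\rangle_Q$ for the average over $Q$. In this section $\|\cdot\|$ is the spatial $L^2$ norm.

### Good cubes

Fix nonzero functions $\varphi_1,\dots,\varphi_d\in C_c^\infty((0,1)^d)$ with mean zero and disjoint supports. For $Q=z+[0,\ell)^d$ with $\ell\ge1$, put $\varphi_i^Q=\varphi_i((\cdot-z)/\ell)$. Define the Gaussian matrix
$$Z(Q)_{ij}=\ell^{1-\gamma}\langle\varphi_i^Qb_j\rangle_Q.$$
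Call $Q$ *$M$-good* if $U(Q)\le M$ and $|Z(Q)e|\ge|e|/M$ for all $e\in\mathbb R^d$.

**Lemma 5.1.** There is a power of two $K=K(d,\gamma,\Lambda)$ with the following property. For every $A$ there is $M$ such that, whenever the sides of $Q_1,\dots,Q_N$ are distinct positive powers of $K$,
$$\mathbb P(\text{fewer than }N/2\text{ of the }Q_n\text{ are }M\text{-good})\le e^{-AN}.$$

*Proof.* For $a_1,\dots,a_d\in\mathbb R^d$, put $\Psi=\sum_i\varphi_ia_i$. By scaling and (1.1),
$$\operatorname{Var}\sum_{i,j}(a_i)_jZ(Q)_{ij}\ge c\int_{|\xi|\le1}|\Pi(\xi)\widehat\Psi(\xi)|^2|\xi|^{2-2\gamma-d}\,d\xi.$$
If the right side vanishes, then $\Psi$ is curl-free, by analyticity of $\widehat\Psi$. The supports are disjoint, so each $\varphi_ia_i$ is curl-free. If $a_i\ne0$, then $\varphi_i$ is constant in the directions orthogonal to $a_i$. This is impossible for $d\ge2$.

Hence the covariance matrix of the $d^2$ entries of $Z(Q)$ is at least $2c_0I$, with $c_0>0$ independent of $Q$.

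If $Q,Q'$ have sides $\ell\le\ell'$, then
$$|\operatorname{Cov}(Z(Q)_{ij},Z(Q')_{i'j'})|\le C(\ell\ell')^{1-\gamma}\int|\widehat\varphi_{i'}(\ell'\xi)|S(\xi)\,d\xi\le C(\ell/\ell')^{1-\gamma}.$$
For $K$ large, the Schur test shows that the joint covariance of $(Z(Q_n))_{n\le N}$ is at least $c_0I$. Thus, in law,
$$Z(Q_n)=\sqrt{c_0}\,Z_n'+Z_n'',$$
where the $Z_n'$ are independent standard Gaussian matrices, independent of $(Z_n'')_n$.

If a matrix has least singular value below $1/M$, then one of its columns is within $\sqrt d/M$ of the span of the others. Given $(Z_n'')_n$, this has probability at most $C/M$ for each $n$, independently. So the probability that the second condition of goodness fails for at least $N/4$ indices is at most $2^N(C/M)^{N/4}$.

By Lemma 2.2, the probability that the first condition fails for at least $N/4$ indices is at most $e^{(C-M/4)N}$. Take $M$ large. ∎

For $n\in\mathbb Z$, let $Q_n(x)$ be the cube of the grid $K^n\mathbb Z^d$ containing $x$. Put $\Omega_N=(-K^{60N},K^{60N})^d$. Choose $A=60d\log K+1$, fix the corresponding $M$, and say *good* for $M$-good.

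By a union bound and Borel–Cantelli, almost surely the following holds for all large $N$:
$$\text{for every }x\in\Omega_N,\text{ at least }N/2\text{ of the cubes }Q_{N+1}(x),\dots,Q_{2N}(x)\text{ are good.}\tag{5.1}$$

### Decay of averaged gradients

**Proposition 5.2.** There is $\beta=\beta(d,\gamma,\Lambda)\in(0,1]$ with the following property. Assume (5.1) and put $L=K^N$. Let $v,f\in H^1(\Omega_N)$ satisfy $\nu\Delta v-b\cdot\nabla v=f$, and put $G_n(x)=\langle\nabla v\rangle_{Q_n(x)}$. Then
$$\|G_{2N}\|^2\le CL^{-\beta}\|\nabla v\|^2+CL^8\|\nabla f\|^2.$$

*Proof.* The martingale difference $\mathsf d_n=G_{n-1}-G_n$ has mean zero on every grid cube of side $K^n$. Also, $G_n\to\nabla v$ in $L^2$ as $n\to-\infty$.

*Step 1: one good cube.* Let $Q=z+[0,\ell)^d$ be a good grid cube, with $\ell=K^n$ and $N<n\le2N$. Define vector fields $h_1,\dots,h_d$ by
$$(h_i)_j=-\ell^{1-\gamma}\sum_m\partial_m\varphi_i^Q\,\big(k_{mj}-k_{mj}(z)\big).$$
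Goodness gives $[h_i]_{C^\alpha(Q)}\le CM\ell^{-\alpha}$. Integration by parts and the antisymmetry of $k$ give
$$\langle(h_i)_j\rangle_Q=Z(Q)_{ij},\qquad\langle h_i\cdot\nabla v\rangle_Q=\ell^{1-\gamma}\langle\varphi_i^Q\,b\cdot\nabla v\rangle_Q.$$

Test the equation with $\varphi_i^Q$. This function has mean zero, so we may apply Poincaré's inequality to $f$. We obtain
$$|\langle h_i\cdot\nabla v\rangle_Q|\le C\nu\ell^{-\gamma}\langle|\nabla v|^2\rangle_Q^{1/2}+C\ell^{2-\gamma}\langle|\nabla f|^2\rangle_Q^{1/2}.$$

On the other hand, on $Q$ we have $\nabla v=G_n+\sum_{m\le n}\mathsf d_m$. Hence
$$\langle h_i\cdot\nabla v\rangle_Q=(Z(Q)G_n)_i+\sum_{m\le n}\langle h_i\cdot\mathsf d_m\rangle_Q.$$
In the $m$th summand, subtract from $h_i$ its mean on each cube of side $K^m$. This bounds the summand by $CMK^{-\alpha(n-m)}\langle|\mathsf d_m|^2\rangle_Q^{1/2}$.

Now use $|G_n|\le M|Z(Q)G_n|$ and the Cauchy–Schwarz inequality. On $Q$ we get
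$$|G_n|^2\le C_1\sum_{m\le n}K^{-\alpha(n-m)}\langle|\mathsf d_m|^2\rangle_Q+C\ell^{-2\gamma}\langle|\nabla v|^2\rangle_Q+C\ell^4\langle|\nabla f|^2\rangle_Q,\tag{5.2}$$
with $C_1=C_1(d,\gamma,\Lambda)$.

*Step 2: summing over scales.* Let $\mathbf 1_n(x)$ be the indicator that $N<n\le2N$ and $Q_n(x)$ is good. For a small $\eta>0$, put
$$w_n=\prod_{m\ge n}(1+\eta\mathbf 1_m)^{-1}.$$
This weight is at most $1$ and is constant on grid cubes of side $K^n$. It satisfies $w_{n+1}=(1+\eta\mathbf 1_n)w_n$. By orthogonality,
$$\int w_n|G_{n-1}|^2-\int w_{n+1}|G_n|^2=\int w_n|\mathsf d_n|^2-\eta\int w_n\mathbf 1_n|G_n|^2.$$
Sum over all $n\le2N$. Since $w_{2N+1}=1$ and $w_n=w_{N+1}$ for $n\le N$,
$$\|G_{2N}\|^2=\int w_{N+1}|\nabla v|^2-\sum_{n\le2N}\int w_n|\mathsf d_n|^2+\eta\sum_{n=N+1}^{2N}\int w_n\mathbf 1_n|G_n|^2.\tag{5.3}$$

Apply (5.2) to the last term, using $w_n\le(1+\eta)^{n-m}w_m$ for $m\le n$. That term is at most
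$$\Big(\eta C_1\sum_{j\ge0}\big((1+\eta)K^{-\alpha}\big)^j\Big)\sum_{m\le2N}\int w_m|\mathsf d_m|^2+CL^{-2\gamma}\|\nabla v\|^2+CL^8\|\nabla f\|^2.$$
Choose $\eta$ so that the factor in large parentheses is at most $1$. The martingale differences are then absorbed by the negative sum in (5.3).

By (5.1), $w_{N+1}\le(1+\eta)^{-N/2}$. The proposition follows with
$$\beta=\min\Big\{1,\ 2\gamma,\ \frac{\log(1+\eta)}{2\log K}\Big\}.\qquad∎$$

### Proof of Theorem 3

For large $t$, choose the largest $N$ such that $L=K^N\le t^{1/20}$. The half-width of $\Omega=\Omega_N$ then lies between $t^2$ and $t^3$.

Almost surely, for all large $t$, (5.1) holds and $\sup_\Omega|b|\le\log t$. To leave $\Omega$ before time $2t$, the noise must then move by at least $t^2-2t\log t$. This has probability at most $e^{-t}$.

Let $u(s)$ be the density of the diffusion killed on leaving $\Omega$, extended by zero. It solves $\partial_su=\nu\Delta u-b\cdot\nabla u$ with Dirichlet boundary conditions. The drift drops out of the energy identity, so $\|u(s)\|$ is decreasing. That identity and Nash's inequality give
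$$2\nu\int_t^\infty\|\nabla u(s)\|^2\,ds\le\|u(t)\|^2\le Ct^{-d/2}.$$

Put $T=L^5\le t^{1/4}$ and
$$v(s)=\frac1T\int_0^\infty e^{-r/T}u(s+r)\,dr,\qquad\mathcal E(s)=\|\nabla u(s)\|^2+\|\nabla v(s)\|^2.$$
Then $v(s)\in H_0^1(\Omega)$ and $\|v(s)\|_{L^1}\le1$. Integration by parts in $r$ and Jensen's inequality give, respectively,
$$\nu\Delta v-b\cdot\nabla v=\frac{v-u}T,\qquad\int_t^\infty\mathcal E(s)\,ds\le Ct^{-d/2}.\tag{5.4}$$

Fix $s\in[t,2t]$. Proposition 5.2 with $f=(v-u)/T$ gives
$$\|G_{2N}\|^2\le CL^{-\beta}\mathcal E.\tag{5.5}$$
Testing the equation in (5.4) with $v-u$ gives
$$\|v-u\|^2\le C(T+T^2\log^2t)\,\mathcal E\le Ct^{3/4}\mathcal E.\tag{5.6}$$

The field $\nabla v-G_{2N}$ has mean zero on every grid cube of side $L^2$. By Poincaré's inequality and duality, its $\dot H^{-1}(\mathbb R^d)$ norm is at most $CL^2\|\nabla v\|$.

Let $R>0$ and split the Fourier transform of $v$ at $|\xi|=1/R$. At low frequencies use $\|v\|_{L^1}\le1$. At high frequencies use $\nabla v=G_{2N}+(\nabla v-G_{2N})$. This yields
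$$\|v\|^2\le CR^{-d}+CR^2\|G_{2N}\|^2+CL^4\|\nabla v\|^2.$$
Together with (5.5) and (5.6),
$$\|u(s)\|^2\le CR^{-d}+C\big(R^2L^{-\beta}+t^{3/4}\big)\mathcal E(s).$$

Take $R=t^{1/2}L^{\beta/4}$ and average over $s\in[t,2t]$. Using (5.4) and $d\ge2$, we find
$$\|u(2t)\|^2\le Ct^{-d/2}\big(L^{-\beta/2}+t^{-1/4}\big)\le Ct^{-d/2-\beta/40}.$$
By the Cauchy–Schwarz inequality, for every $y\in\mathbb R^d$ and $r>0$,
$$P^b(|X_{2t}-y|\le r)\le Cr^{d/2}t^{-d/4-\beta/80}+e^{-t}.$$
Take $\delta=\beta/(100d)$ and $r=(2t)^{1/2+\delta}$. The right side is then at most $(2t)^{-\delta}$ for large $t$. The variance bound follows by taking $y$ to be the quenched mean. ∎
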